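\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}

\title{Traces, squares, and $2$-blocks with quaternion defect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof, without the classification of finite simple groups, that $2$-blocks with quaternion defect groups have Morita--Frobenius number $1$ and satisfy Donovan's conjecture. The same method shows that such a block is determined up to Morita equivalence by its decomposition matrix.
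\end{abstract}

\maketitle

\section{Introduction.}

Erdmann \cite{Er} described the basic algebras of blocks with quaternion defect groups by quivers and relations. When there are two simple modules, one relation contains a scalar that her methods do not determine, and this left infinitely many possible Morita equivalence classes for each defect group. Eaton, Eisele, Kessar, Linckelmann and Schaeffer Fry \cite{EEKLS} recently reduced the possibilities to finitely many. They reduce to quasisimple groups and their extensions of degree $2$, and then work through the classification of finite simple groups, using Bonnaf\'e--Dat--Rouquier equivalences and computer calculations. Our purpose is to prove their main theorem by linear algebra inside the block.

Let $\CO$ be a complete discrete valuation ring of characteristic zero whose residue field $k$ is algebraically closed of characteristic $2$. Let $Q_{2^n}$, for $n\geq 3$, be the (generalised) quaternion group of order $2^n$. As in \cite{EEKLS}, Morita--Frobenius numbers are taken with $\CO$ absolutely unramified.

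\begin{Theorem}[{\cite[Thm.~1.1]{EEKLS}}]\label{main1}
Let $G$ be a finite group and $B$ a block of $\CO G$ with defect group $Q_{2^n}$. Then $B$ has Morita--Frobenius number $1$. For each $n$, such blocks fall into finitely many Morita equivalence classes, both over $\CO$ and over $k$.
\end{Theorem}

Combining our proof with the known generalised decomposition numbers gives a sharper statement.

\begin{Theorem}\label{main2}
Two blocks over $\CO$ with defect group $Q_{2^n}$ are Morita equivalent if and only if their decomposition matrices agree up to the order of rows and columns.
\end{Theorem}

Write $2.\PGL_2(q)$ for the double cover of $\PGL_2(q)$ with quaternion Sylow $2$-subgroups. Fix odd prime powers with $(q_1-1)_2=(q_2+1)_2=2^{n-1}$ and, if $n\geq4$, with $(q_3-1)_2=(q_4+1)_2=2^{n-2}$.

\begin{Corollary}\label{main3}
A block over $\CO$ with defect group $Q_{2^n}$ is Morita equivalent to the principal block of exactly one of the groups
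\[
Q_{2^n},\quad \SL_2(q_1),\quad \SL_2(q_2),\quad 2.\PGL_2(q_3),\quad 2.\PGL_2(q_4),\quad 2.A_7 .
\]
The fourth and fifth occur only for $n\geq4$, and the last only for $n=4$.
\end{Corollary}

This contains the classification in \cite[Thm.~1.3, Cor.~1.4]{EEKLS}. It also answers the question, left open there, of whether every such block is Morita equivalent to a principal block. Theorems~\ref{main1} and~\ref{main2} are independent of the classification of finite simple groups. Corollary~\ref{main3} depends on it only through a theorem of Macgregor \cite{Ma}, which excludes one decomposition matrix with three simple modules.

The idea is as follows. Suppose that $B$ has two simple modules. Its basic algebra can be rebuilt from the lattice of character values of $B$ and the characteristic polynomials of one element $\alpha$, which lifts a loop of the quiver. These polynomials have degree at most $2$, so they are given by the traces of $\alpha$ and $\alpha^2$. Adding a square-zero element to $\alpha$ shows that the traces of $\alpha^2$ matter only modulo twice the lattice. To this precision they are given by the squaring map on the commutator quotient of $k\otimes B$. In a group algebra that map comes from $g\mapsto g^2$, so Galois conjugation does not change it.

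The closest earlier work is that of Eisele \cite{Ei}, who proved Theorem~\ref{main2} for three simple modules, assuming that $\CO$ contains $\zeta+\zeta^{-1}$ for a root of unity $\zeta$ of order $2^{n-1}$. From him we take the method of rebuilding an order from its Peirce components by self-duality. Since we need $\CO$ unramified, we include a proof for three simple modules, along the lines of his. The squaring map goes back to Brauer and K\"ulshammer \cite{Ku}, and the ideals it defines have been used to study socle scalars over $k$ in \cite{HZ,Zi}. Lemma~\ref{galois} is a variant of Kessar's theorem \cite{Ke} that Galois conjugate blocks are isotypic. The new step is the use of the squaring map over $\CO$ in Proposition~\ref{two}. Donovan's conjecture for arbitrary defect groups has been announced in \cite{OA1,OA2}. We use neither those preprints nor any result of \cite{EEKLS}.

Section~\ref{sec:gen} introduces the trace lattice, and Section~\ref{sec:back} records what we need from Erdmann's classification. Sections~\ref{sec:two} and~\ref{sec:three} treat two and three simple modules, and these four sections suffice for Theorem~\ref{main1}. Section~\ref{sec:dec} is needed only for Theorem~\ref{main2} and its corollary. The results above are deduced in Section~\ref{sec:proofs}.

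\section{Generalities.}\label{sec:gen}

\subsection{Notation}

The ring $\CO$ contains the ring of Witt vectors $W(k)$, and the block idempotents of $\CO G$ lie in $W(k)G$. A Morita equivalence over $W(k)$ gives one over $\CO$ and one over $k$. We therefore assume from now on that $\CO=W(k)$, so that $k=\CO/2\CO$.

Let $K$ be the field of fractions of $\CO$. Let $L=K(\xi)$, where $\xi$ is a root of unity of $2$-power order divisible by $|G|_2$ for the groups $G$ under consideration. Then $L$ is a splitting field for these groups. Let $\sigma$ be the automorphism of $\CO$ lifting the Frobenius automorphism of $k$. The $2$-power cyclotomic polynomials are irreducible over $K$, so $\sigma$ extends to $L$ with $\sigma(\xi)=\xi$. It acts on $\CO G$ through the coefficients. The \emph{Morita--Frobenius number} of a block $B$ is the least $m\geq1$ such that $B$ and $\sigma^m(B)$ are Morita equivalent as $\CO$-algebras.

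Let $B$ be a block of $\CO G$ with $l$ simple modules. Choose orthogonal primitive idempotents $e_0,\dots,e_{l-1}$ of $B$, one from each conjugacy class, and let $\Lambda=\bigoplus_{i,j}e_iBe_j$ be the basic algebra. Then
\[
\Lambda\subseteq A:=L\otimes_\CO\Lambda=\prod_{\chi\in\Irr(B)}\End_L(V_\chi).
\]
The restriction of $\chi$ to $\Lambda$ is the trace on $V_\chi$, and $\dim e_iV_\chi=\chi(e_i)$ is the decomposition number $d_{\chi i}$. Objects attached to a second block $B'$ carry a prime.

\begin{Lemma}[{cf.\ \cite[Prop.~4.1]{Ei}}]\label{dual}
If $e,f\in\Lambda$ are idempotents, then
\[
f\Lambda e=\{w\in fAe : w\cdot e\Lambda f\subseteq f\Lambda f\}.
\]
\end{Lemma}

\begin{proof}
Extend a symmetrising form $\tau$ of $\Lambda$ linearly to $A$. Expanding in dual bases shows that $w\in A$ lies in $\Lambda$ if $\tau(w\Lambda)\subseteq\CO$. If $w$ lies in the right-hand side and $a\in\Lambda$, then $\tau(wa)=\tau(w\cdot eaf)\in\CO$. The other inclusion is clear.
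\end{proof}

\subsection{The trace lattice and its squaring map}

For $a\in\CO G$ put $\tr(a)=(\chi(a))_{\chi\in\Irr(B)}$. The \emph{trace lattice} of $B$ is the $\CO$-module
\[
\CT=\tr(\CO G)=\tr(B)=\tr(\Lambda)\subseteq L^{\Irr(B)}.
\]
We write $\CT_i$ for the set of $t\in\CT$ such that $t_\chi=0$ whenever $d_{\chi i}=0$. Note that $\tr(\Lambda e_i\Lambda)=\tr(e_i\Lambda e_i)\subseteq\CT_i$.

Since the character table of $G$ is invertible, the kernel of $\tr$ on $B$ is the span $[B,B]$ of the additive commutators. Thus $\CT/2\CT\cong\bar B/[\bar B,\bar B]$, where $\bar B=k\otimes B$. Modulo $[\bar B,\bar B]$ we have $(a+b)^2\equiv a^2+b^2$ and $(ab)^2\equiv(ba)^2$. So there is a well-defined additive map
\[
F\colon\CT/2\CT\to\CT/2\CT,\qquad F(\tr(a))=\tr(a^2),
\]
and it satisfies $F(ct)=c^2F(t)$ for $c\in k$.

Consider the elements $uj$, where $u\in G$ is a $2$-element and $j$ is an idempotent of $\CO C_G(u)$. They span $\CO G$, because an element of odd order is an $\CO$-linear combination of idempotents in the group algebra of the cyclic group it generates. Moreover
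\begin{equation}\label{square}
F(\tr(uj))=\tr(u^2j).
\end{equation}
If $j$ is primitive in $\CO C_G(u)$, then $\tr(uj)$ is either zero or a column of the generalised decomposition matrix of $B$ belonging to $u$, and all columns arise in this way. So these columns span $\CT$, and $F$ sends a column for $u$ to a sum of columns for $u^2$.

\begin{Lemma}\label{galois}
Let $B'=\sigma(B)$ and $e_i'=\sigma(e_i)$. Identify $\chi\in\Irr(B)$ with the character $\chi'\colon g\mapsto\sigma(\chi(g))$ of $B'$. Then the decomposition numbers of $B$ and $B'$ agree, $\CT=\CT'$, and $F=F'$.
\end{Lemma}

\begin{proof}
We have $\chi'(\sigma(a))=\sigma(\chi(a))$ for $a\in\CO G$. For $u$ and $j$ as above, $\chi(uj)$ is the trace of $u$ on the image of $j$. It is a sum of powers of $\xi$, hence is fixed by $\sigma$. Therefore
\[
\tr'(u\,\sigma(j))=\tr(uj).
\]
Taking $u=1$ gives the first assertion, and the second follows because these vectors span $\CT'$ and $\CT$. The same identity for $u^2$, together with \eqref{square}, shows that $F$ and $F'$ agree on a spanning set. Both are additive and semilinear, so they are equal.
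\end{proof}

\section{Background on blocks with quaternion defect groups}\label{sec:back}

From now on $B$ has defect group $Q_{2^n}$, and $s=2^{n-2}$. Paths are read from left to right, so an arrow $i\to j$ lies in $e_i(k\otimes\Lambda)e_j$. The following is due to Olsson \cite{Ol} and Erdmann \cite[Tables]{Er}. The full presentations are collected in \cite[\S4]{Bl} and \cite[\S2]{Ei}, and the decomposition matrices in \cite[\S2]{Ma}. We list only the relations that we use.

\begin{Theorem}\label{erdmann}
If $l=1$, then $B$ is nilpotent. Otherwise $B$ has one of five types, with decomposition matrix as follows. Each row is written as a word $d_{\chi0}d_{\chi1}$ or $d_{\chi0}d_{\chi1}d_{\chi2}$, and types $2A$, $2B$, $3B$ require $n\geq4$.
\[
\begin{array}{c|c|c|c}
\text{type}&\chi_1,\ \chi_2,\ \chi_3,\ \chi_4&s-1\text{ characters}&\text{the others}\\
&(\text{height }0)&(\text{height }1)&(\text{height }n-2)\\ \hline
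2A&10,\ 10,\ 11,\ 11&21&01\\
2B&10,\ 10,\ 11,\ 11&01&21\\
3A&100,\ 110,\ 101,\ 111&211&010,\ 001\\
3B&100,\ 110,\ 101,\ 111&010&211,\ 001\\
3K&100,\ 010,\ 001,\ 111&011&110,\ 101
\end{array}
\]
\begin{enumerate}[\rm(i)]
\item If $l=2$, the quiver of $k\otimes\Lambda$ has a loop $\alpha$ at $0$ and arrows $\beta\colon0\to1$, $\gamma\colon1\to0$. In type $2B$ it also has a loop $\eta$ at $1$, with $\gamma\beta=\eta^{s-1}$. In both types $\alpha^2$ lies in the ideal generated by $\beta\gamma$.
\item If $l=3$, the quiver has arrows $\beta_i\colon0\to i$ and $\gamma_i\colon i\to0$ for $i=1,2$. In type $3B$ it also has a loop $\eta$ at $1$, and in type $3K$ it also has arrows $\mu\colon1\to2$, $\nu\colon2\to1$. The following relations hold.
\begin{itemize}
\item Each of $\beta_i\gamma_i\beta_i$ and $\gamma_i\beta_i\gamma_i$ equals a path through the vertex $3-i$, except possibly for $i=1$ in type $3B$.
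\item In type $3B$, $\gamma_1\beta_1=\eta^{s-1}$, and each of $\beta_1\eta$ and $\eta\gamma_1$ equals a path through the vertex $2$.
\item In type $3K$, $\gamma_1\beta_2=(\mu\nu)^{s-1}\mu$ and $\gamma_2\beta_1=(\nu\mu)^{s-1}\nu$.
\end{itemize}
\end{enumerate}
\end{Theorem}

We lift each arrow $i\to j$ to $e_i\Lambda e_j$. By Nakayama's lemma the paths in these lifts span $\Lambda$ over $\CO$.

\begin{Lemma}\label{pure}
Suppose that $l\geq2$. An element of $\Lambda$ lies in $\Lambda e_i\Lambda$ if and only if it annihilates every $V_\chi$ with $d_{\chi i}=0$.
\end{Lemma}

\begin{proof}
Let $N=\Lambda/\Lambda e_i\Lambda$. Then $L\otimes N$ is the product of the $\End_L(V_\chi)$ with $d_{\chi i}=0$, and its dimension $r$ can be read from the decomposition matrix. The lemma says that $N$ is torsion-free, so it suffices to span $k\otimes N$ by $r$ elements. Setting all paths through $i$ equal to zero in the relations above gives the following spanning sets.
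\[
\begin{array}{l|l|l}
\text{type and vertex}&\text{spanning set of }k\otimes N&r\\ \hline
2A,\,2B;\ i=1&e_0,\ \alpha&2\\
2A;\ i=0&e_1&1\\
2B;\ i=0&e_1,\eta,\dots,\eta^{s-2}&s-1\\
3A;\ i=0&e_1,\ e_2&2\\
3B;\ i=0&e_2,\ e_1,\eta,\dots,\eta^{s-2}&s\\
3K;\ i=0&\text{paths in }\mu,\nu\text{ of length}\leq2s-2&4s-2\\
3B;\ i=2&e_0,\ \beta_1,\ \gamma_1,\ \beta_1\gamma_1,\ e_1,\eta,\dots,\eta^{s-1}&s+4\\
\text{all other cases}&\text{paths in }\beta_{3-i},\gamma_{3-i}\text{ of length}\leq2&6
\end{array}
\]
In each case the set has $r$ elements.
\end{proof}

\section{Two simple modules}\label{sec:two}

In this section $l=2$. Put $e=e_0$, $f=e_1$, $E=f\Lambda f$ and $M=e\Lambda f$. Let $\beta\in M$ be a lift of the arrow $0\to1$. Call an element $\alpha\in e\Lambda e$ a \emph{generator} if
\[
e\Lambda e=\CO e+\CO\alpha+e\Lambda f\Lambda e .
\]
By Theorem~\ref{erdmann}(i), any lift of the loop at $0$ is a generator.

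\begin{Lemma}\label{gens}
\begin{enumerate}[\rm(i)]
\item We have $\tr(e\Lambda e)=\CT_0$, and $\tr$ maps $E$ bijectively onto $\CT_1$.
\item An element $\alpha\in e\Lambda e$ is a generator if and only if $(1,1)$ and $(\chi_1(\alpha),\chi_2(\alpha))$ span the projection of $\CT$ to the coordinates $\chi_1,\chi_2$.
\item If $\alpha$ is a generator, then $M=\beta E+\alpha\beta E$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Every $V_\chi$ with $d_{\chi i}=0$ has dimension $1$. So if $a\in\Lambda$ has $\tr(a)\in\CT_i$, then $a$ annihilates these modules, and $a\in\Lambda e_i\Lambda$ by Lemma~\ref{pure}. Hence $\CT_i=\tr(e_i\Lambda e_i)$. The trace is injective on $E$ because $\dim fV_\chi\leq1$ for all $\chi$.

(ii) By Lemma~\ref{pure}, the map $(\chi_1,\chi_2)$ identifies $\Lambda/\Lambda f\Lambda=e\Lambda e/e\Lambda f\Lambda e$ with that projection.

(iii) Every path from $0$ to $1$ contains $\beta$, so $M=e\Lambda e\cdot\beta E$. Since $f\Lambda e\Lambda f$ lies in the radical $J(E)$, this gives $M=\beta E+\alpha\beta E+MJ(E)$. Now apply Nakayama's lemma.
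\end{proof}

\begin{Proposition}\label{two}
Let $B$ and $B'$ be blocks of the same type, $2A$ or $2B$. Suppose that $\Irr(B)$ and $\Irr(B')$ are identified so that the decomposition numbers agree and $\CT=\CT'$. Suppose also that $F(\tr\alpha)=F'(\tr\alpha)$ for some generator $\alpha$ of $B$. Then $\Lambda\cong\Lambda'$ as $\CO$-algebras.
\end{Proposition}

\begin{proof}
By Lemma~\ref{gens}(i) and (ii), $B'$ has a generator $\alpha'$ with $\tr(\alpha')=\tr(\alpha)$. The hypothesis on $F$ gives
\[
\tr(\alpha^2)-\tr(\alpha'^2)=2t\qquad\text{for some }t\in\CT.
\]

\emph{Step 1: we may assume that $t=0$.}
If $d_{\chi0}\leq1$, then $\chi(\alpha^2)=\chi(\alpha)^2$, and likewise for $\alpha'$. So $t$ is supported on the characters with row $21$. In particular $t\in\CT_1$, so $t=\tr(\tilde t)$ for some $\tilde t\in E'$.

Let $\chi$ have row $21$, and let $v$ span $f'V'_\chi$. Since $M'$ spans $e'A'f'$ over $L$, Lemma~\ref{gens}(iii) shows that $\beta'v$, $\alpha'\beta'v$ is a basis of $e'V'_\chi$. Define $w\in f'A'e'$ by
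\[
w(\beta'v)=0,\qquad w(\alpha'\beta'v)=t_\chi v
\]
on each such $V'_\chi$, and by $w=0$ on the other modules. Then $w\beta'=0$ and $w\alpha'\beta'=\tilde t$. Hence $wM'\subseteq E'$ by Lemma~\ref{gens}(iii), and so $w\in\Lambda'$ by Lemma~\ref{dual}.

Put $\alpha''=\alpha'+\beta'w$. This is again a generator, since $\beta'w\in e'\Lambda'f'\Lambda'e'$. From $w\beta'=0$ we get $\tr(\beta'w)=0$ and $(\beta'w)^2=0$. Therefore
\[
\tr(\alpha'')=\tr(\alpha),\qquad
\tr(\alpha''^2)=\tr(\alpha'^2)+2\tr(w\alpha'\beta')=\tr(\alpha^2).
\]
Replace $\alpha'$ by $\alpha''$.

\emph{Step 2: the isomorphism.}
The spaces $eV_\chi$ and $e'V'_\chi$ have dimension at most $2$, and $L$ has characteristic zero. So $\alpha$ and $\alpha'$ now have the same characteristic polynomial on them.

If $\dim V_\chi>1$, let $v$ span $fV_\chi$. By Lemma~\ref{gens}(iii), $V_\chi$ has the basis $(v,\beta v)$ if the row of $\chi$ is $11$, and the basis $(v,\beta v,\alpha\beta v)$ if it is $21$. If $\dim V_\chi=1$, take any basis. Choose bases of the $V'_\chi$ in the same way, and use them to identify $A$ with $A'$.

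Then $e=e'$, $f=f'$ and $\beta=\beta'$. Also $\alpha=\alpha'$, because on $eV_\chi$ both act by the companion matrix of the same polynomial. Lemma~\ref{gens}(i) gives $E=E'$, and Lemma~\ref{gens}(iii) gives $M=M'$. Lemma~\ref{dual} then gives $f\Lambda e=f\Lambda'e$. Finally
\[
e\Lambda e=\CO e+\CO\alpha+M\cdot f\Lambda e=e\Lambda'e .
\]
Thus $\Lambda=\Lambda'$.
\end{proof}

\section{Three simple modules}\label{sec:three}

With three simple modules there is no loop at the vertex $0$, and the squaring map is not needed. The argument is an adaptation of \cite[Thm.~4.2]{Ei}.

\begin{Proposition}\label{three}
Let $B$ and $B'$ be blocks of the same type, $3A$, $3B$ or $3K$. Suppose that $\Irr(B)$ and $\Irr(B')$ are identified so that the decomposition numbers agree and $\CT=\CT'$. Then $\Lambda\cong\Lambda'$ as $\CO$-algebras.
\end{Proposition}

\begin{proof}
Put $e=e_0$, $f=e_1+e_2$, $E=f\Lambda f$, $M=e\Lambda f$, and $E_i=e_i\Lambda e_i$ for $i=1,2$. As there is no loop at $0$, we have $e\Lambda e=\CO e+M\cdot f\Lambda e$. By Lemma~\ref{dual} it therefore suffices to identify $V_\chi$ with $V'_\chi$, compatibly with the idempotents, so that $E=E'$ and $M=M'$.

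\emph{Step 1: the algebra $E$.}
For $i=1,2$ we have $\dim e_iV_\chi\leq1$, so $\tr$ is injective on $E_i$. We claim that $\tr(E_i)=\CT_i$; take $i=1$, the other case being the same. Any $t\in\CT_1$ has the form $\tr(ce+a_1+a_2)$ with $c\in\CO$ and $a_i\in E_i$. Evaluating at $\chi_1$ gives $c=0$. Then $a_2$ annihilates every $V_\chi$ with $d_{\chi1}=0$. So $a_2\in\Lambda e_1\Lambda$ by Lemma~\ref{pure}, and $t\in\tr(E_1)$.

Every path from $1$ to $2$ contains $\gamma_1\beta_2$ or $\mu$. Put $m=\gamma_1\beta_2$ in types $3A$ and $3B$, and $m=\mu$ in type $3K$. Using the relation for $\gamma_1\beta_2$ in type $3K$ and Nakayama's lemma, we get $e_1\Lambda e_2=E_1mE_2$ in all cases. Choose a basis vector $v_i$ of each non-zero $e_iV_\chi$, for $i=1,2$, with $v_1=mv_2$ whenever both exist. Do the same for $B'$, and use these bases to identify $fV_\chi$ with $f'V'_\chi$. Then $E_i=E_i'$ and $m=m'$. Hence $e_1\Lambda e_2=e_1\Lambda'e_2$, and Lemma~\ref{dual} gives $E=E'$. By Lemma~\ref{pure}, the ideal $I=f\Lambda e\Lambda f=E\cap\Lambda e\Lambda$ then equals $I'$.

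\emph{Step 2: the character $\chi_4$.}
Write $V=V_{\chi_4}$. Since $\chi_4$ is the only character with row $111$, it is fixed by $\operatorname{Gal}(L/K)$ and takes values in $K$. The image of $e\Lambda e_i$ in $\End_L(V)$ is therefore free of rank $1$ over $\CO$. Indeed, it embeds in $K$ by $a\mapsto\chi_4(ac)$, for any $c\in e_i\Lambda e$ that acts non-trivially on $V$.

For $i=1,2$ choose $\beta_i\in e\Lambda e_i$ which generates this image and whose reduction modulo $2$ is not in the square of the radical. This is possible because a module is not the union of two proper submodules. By the second condition $\beta_1$ and $\beta_2$ represent the two arrows starting at $0$. So $M=\beta E$, where $\beta=\beta_1+\beta_2$.

Both $\beta_2$ and $\beta_1m$ lie in $e\Lambda e_2$, so in $V$ we have $\beta_2v_2=\lambda\beta_1v_1$ for some $\lambda\in K^\times$. By the first condition $(e_1Ie_i)v_i=e_1\Lambda e\,\beta_iv_i$. Hence
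\[
(e_1Ie_2)v_2=\lambda\,(e_1Ie_1)v_1 ,
\]
and these are non-zero finitely generated $\CO$-modules. Since $I=I'$, it follows that $\lambda'/\lambda\in\CO^\times$. After multiplying $\beta_2'$ by a unit we may assume that $\lambda=\lambda'$.

\emph{Step 3: the module $M$.}
Suppose that $fV_\chi\neq0$. Since $M=\beta E$, the map $\beta\colon fV_\chi\to eV_\chi$ is surjective, and so is $\beta'$. These two maps have the same kernel. For $\chi=\chi_4$ this is Step~2. For any other $\chi$, the decomposition matrix shows that both maps are zero or both are bijective. We can therefore identify $eV_\chi$ with $e'V'_\chi$, for every $\chi$, so that $\beta=\beta'$. Then $M=\beta E=M'$.
\end{proof}

\section{Generalised decomposition numbers}\label{sec:dec}

We now check that the hypotheses of Propositions~\ref{two} and~\ref{three} hold for any two blocks of the same type. Write $Q_{2^n}=\langle x,y\rangle$, where $x$ has order $2s$ and $y^2=x^s=z$. Let $\zeta\in L$ be a root of unity of order $2s$. Let $\psi_1,\dots,\psi_{s-1}$ be the characters with the repeated row in Theorem~\ref{erdmann}, and call that row $\rho$.

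The generalised decomposition numbers of $B$ were studied by Olsson \cite{Ol}. We use his results in the form given by Cabanes and Picaronny \cite{CP}: two blocks with defect group $Q_{2^n}$ and the same fusion system are isotypic. The fusion system is determined up to isomorphism by $l$.

\begin{Proposition}\label{columns}
Suppose that $l\geq2$. There are a numbering of the $\psi_h$, a partition of $\{\chi_1,\dots,\chi_4\}$ into two pairs $X$ and $Y$, and signs $\varepsilon_\chi$, $\varepsilon_h$, such that the generalised decomposition matrix of $B$ consists of the following columns.
\begin{enumerate}[\rm(a)]
\item The $l$ columns of the decomposition matrix.
\item $l$ columns for $z$, which span a pure sublattice $\CZ$ of $\ZZ^{\Irr(B)}$.
\item For $1\leq i\leq s-1$, one column $\pm c_i$ for $x^i$. The entries of $c_i$ are $\varepsilon_\chi$ at $\chi\in X$, $(-1)^i\varepsilon_\chi$ at $\chi\in Y$, $\varepsilon_h(\zeta^{ih}+\zeta^{-ih})$ at $\psi_h$, and $0$ elsewhere.
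\item If $l=2$, one column $c_y$ for $y$, with entries $\pm1$ at $\chi_1,\dots,\chi_4$ and $0$ elsewhere.
\end{enumerate}
\end{Proposition}

\begin{proof}
An isotypy gives a bijection of characters that preserves heights. Under it the generalised decomposition matrices agree, up to the signs of the rows and an invertible integral change of the columns of each subsection (see \cite{Sa}). By \cite{CP} we may therefore take $B$ to be the principal block of $\SL_2(q_2)$ or of $2.\PGL_2(q_4)$.

In these groups $z$ is central. Its columns are thus those of (a), up to the signs of the rows, and they span a pure sublattice by Theorem~\ref{erdmann}. The centralisers of the $x^i$ and of $y$ are tori, so their columns are just the character values. These are given by the standard character tables, in which the $\psi_h$ are discrete series characters with $\psi_h(x^i)=-(\zeta^{ih}+\zeta^{-ih})$.
\end{proof}

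\begin{Lemma}\label{match}
Let $B$ and $B'$ be blocks of the same type with defect group $Q_{2^n}$. Then $\Irr(B)$ and $\Irr(B')$ can be identified so that the decomposition numbers agree and $\CT=\CT'$. If $l=2$, this can be done so that $F(\tr\alpha)=F'(\tr\alpha)$ for some generator $\alpha$ of $B$.
\end{Lemma}

\begin{proof}
Columns belonging to different subsections are orthogonal. We first use this to show that the set $\{\pm c_i\}$ depends only on the type, up to permuting characters with equal rows.

If $s=2$, then $l=3$. The vector $c_1$ has entries $\pm1$ at $\chi_1,\dots,\chi_4$ and $0$ elsewhere, and orthogonality to (a) determines it up to sign.

Let $s\geq4$, and write $r_\chi$ for the row of $\chi$. Define $R_h\in\ZZ^l$, for $h\in\ZZ/2s\ZZ$, by
\[
R_0=\sum_{\chi\in X}\varepsilon_\chi r_\chi,\qquad
R_s=\sum_{\chi\in Y}\varepsilon_\chi r_\chi,\qquad
R_{\pm h}=\varepsilon_h\rho\quad(1\leq h\leq s-1).
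\]
Orthogonality of (a) and (c) says that $\sum_hR_h\zeta^{ih}=0$ whenever $s\nmid i$. By Fourier inversion, $R_h$ depends only on the parity of $h$. Reversing all the signs negates each $c_i$, and reversing the $\varepsilon_h$ with $h$ odd interchanges $c_i$ and $c_{s-i}$. So we may assume that all $\varepsilon_h=1$, and then $R_0=R_s=\rho$. Up to interchanging equal rows, there is only one way to split the first four rows into two signed pairs with sum $\rho$:
\[
\begin{array}{ll}
2A\colon\ 21=11+10=11+10,&\quad 2B\colon\ 01=11-10=11-10,\\
3A\colon\ 211=100+111=110+101,&\quad 3B\colon\ 010=110-100=111-101,\\
3K\colon\ 011=010+001=111-100.&
\end{array}
\]
Finally, interchanging $X$ with $Y$ and $\psi_h$ with $\psi_{s-h}$ multiplies $c_i$ by $(-1)^i$. This proves the claim.

If $l=2$, then $c_y$ is determined up to sign by orthogonality to (a) and $c_1$. Being pure, $\CZ$ is the set of all integer vectors orthogonal to (a), (c) and (d). So we can identify the characters of $B$ and $B'$ in such a way that $\CZ=\CZ'$ and the other columns agree up to order and sign. Hence $\CT=\CT'$.

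Now let $l=2$. Since $c_y\in\CT_0$, we have $c_y=\tr(\alpha)$ for some $\alpha\in e\Lambda e$. Orthogonality to (a) gives $(\chi_1(\alpha),\chi_2(\alpha))=\pm(1,-1)$. The projection of $\CT$ to these two coordinates is the local $\CO$-order $\Lambda/\Lambda f\Lambda$ of rank $2$. It contains $(1,1)$ and $(1,-1)$, so it is a proper subring of $\CO^2$ and is spanned by these two elements. By Lemma~\ref{gens}(ii), $\alpha$ is a generator.

Write $c_y=\tr(yj)$ as in Section~\ref{sec:gen}. By \eqref{square}, $F(c_y)$ is represented by $\tr(zj)\in\CZ$. The integers $\chi(yj)$ and $\chi(zj)$ are both congruent to $\chi(j)$ modulo $2$. Thus $F(c_y)$ is represented by an element of $\CZ$ congruent to $c_y$ modulo $2\ZZ^{\Irr(B)}$. As $\CZ$ is pure, such an element is unique modulo $2\CZ\subseteq2\CT$. The same description applies to $F'(c_y)$, so $F(c_y)=F'(c_y)$.
\end{proof}

\section{Proofs of the theorems.}\label{sec:proofs}

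By Puig's theorem \cite{Pu}, a nilpotent block with defect group $Q_{2^n}$ is Morita equivalent to $\CO Q_{2^n}$. This settles the case $l=1$ of all three results, so assume that $l\geq2$.

\begin{proof}[Proof of Theorem~\ref{main1}]
Since $\sigma$ is a ring isomorphism, the block $B'=\sigma(B)$ has the same type as $B$ with respect to the idempotents $\sigma(e_i)$. By Lemma~\ref{galois}, the hypotheses of Proposition~\ref{two} or Proposition~\ref{three} hold. Hence $B$ and $\sigma(B)$ are Morita equivalent over $\CO$.

Finiteness now follows from \cite[Cor.~3.11]{EEL}, but it can also be seen directly. By the two propositions, the Morita equivalence class of $B$ is determined by the decomposition matrix, $\CT$ and $F$. The lattice $\CT$ is spanned by the at most $s+5$ columns of the generalised decomposition matrix. The squared length of a column is a Cartan invariant of a block whose defect group is cyclic or quaternion of order at most $2^n$, so it is at most $2^n$. The entries are therefore integers of the $2^n$-th cyclotomic field whose conjugates all have absolute value at most $2^{n/2}$. This leaves finitely many possibilities for the columns. As $F$ sends each column to a sum of columns modulo $2\CT$, there are also only finitely many possibilities for $F$.
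\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Morita equivalent blocks have the same decomposition matrix. Conversely, two blocks with the same decomposition matrix have the same type. They are Morita equivalent by Lemma~\ref{match} and Propositions~\ref{two} and~\ref{three}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main3}]
The principal blocks of $\SL_2(q_1)$, $\SL_2(q_2)$, $2.\PGL_2(q_3)$, $2.\PGL_2(q_4)$ and $2.A_7$ have types $3A$, $3K$, $2A$, $2B$ and $3B$ respectively \cite[\S2]{Ma}. By \cite[Thm.~1.1]{Ma}, type $3B$ does not occur for $n\geq5$. The result follows from Theorem~\ref{main2}.
\end{proof}

\end{document}
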